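\documentclass{article}

\usepackage[T1]{fontenc}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{theorem}

\newtheorem{thm}{Theorem}
\newtheorem{defn}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{exam}{Example}
\newtheorem{cory}{Corollary}
\newtheorem{rmk}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\lm}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\ep}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\pf}{\noindent\textbf{Proof.} }
\newcommand{\fin}{\hfill$\blacksquare$\medskip}

\title{Vortex Filaments of Every Knot Type}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\section*{Introduction}

The subject of this paper is the knot type of closed curves in $\R^3$ which
move by the vortex filament equation, or binormal flow,
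\begin{equation}\label{vfe}
\gamma_t=\gamma_s\times\gamma_{ss},\qquad |\gamma_s|=1 .
\end{equation}
This equation is an integrable system (see \cite{Has,LP,Sym}). Since it is
local, it does not prevent a filament from passing through itself, and the knot
type can change (see \cite{RSB,CI1}). One therefore asks which knots are
carried by a solution that stays embedded for all time. This is the form that
Kelvin's problem on knotted vortices takes for (\ref{vfe}); for steady Euler
flows it was solved by Enciso and Peralta-Salas \cite{EP}. The rigidly moving
filaments of Kida give torus knots (see \cite{Kida,Kee,IS}), and Calini and
Ivey \cite{CI2} obtained iterated cable knots by deforming multiply covered
circles. As far as we know these were the only examples, so that the question
was open for all hyperbolic knots and all composite knots.

We prove that every knot type and every link type occurs. In fact we can
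prescribe the shape. Given a smooth embedded closed curve $\Gamma$ and
$\delta>0$, there is a smooth closed solution of (\ref{vfe}) which, for all
$t\in\R$, is embedded, is isotopic to $\Gamma$, and lies within distance
$\delta$ of the \emph{fixed} curve $\Gamma$. Its length is less than $9$ times
that of $\Gamma$ (theorem~\ref{main}).

Jerrard and Smets \cite{JS} observed, for their generalized binormal flows,
that oscillations at a small scale change the speed of the underlying curve. To
stop a curve for an infinite time one needs an exact cancellation. A finite gap
curve is stationary for some higher flow of the hierarchy of (\ref{vfe}). We
show that the degree of this flow can be lowered by one by winding the curve
into a thin coil, the cosine of whose angle is close to a zero of a Legendre
polynomial. The new flow turns the coil and leaves the large scale shape
unchanged. After finitely many coilings the flow is (\ref{vfe}) itself.

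The plan is the following. Section~\ref{not} fixes the notations. In
section~\ref{freq} we attach frequencies to a system of cuts in the spectral
plane, and we study how they vary with the cuts. In section~\ref{rep} we
represent filaments by a loop group factorization with constant data on the
cuts. Section~\ref{app} shows that any closed curve can be approximated by such
filaments; here we rely on the density theorem for finite gap curves
(see \cite{Gri,KK}). These three sections adapt known methods of finite gap
theory. The new step is in section~\ref{coil}, where we add a distant cut: we
first treat this cut alone, then the general case, and then the shape of the
resulting curves. The last section contains the main theorem.

\section{Notations and Definitions}\label{not}

We identify $\R^3$ with $\mathfrak{su}(2)$ through the basis
$e_k=-\frac{i}{2}\sigma_k$, where the $\sigma_k$ are the Pauli matrices, and we
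set $e=e_3$. Then $[X,X']=X\times X'$, $\langle X,X'\rangle=-2\tr XX'$ and
$\langle X,X\rangle=4\det X$. These operations are extended bilinearly to
$\C^3$. We write $\T=\R/2\pi\Z$.

Let $\gamma$ be a closed curve of length $\ell$, parametrized by arc length,
and let $T=\gamma_s$. Its \emph{extended frame}, its \emph{monodromy} and its
\emph{discriminant} are defined, for $\lm\in\C$, by
$$
\Phi_s=\lm\,\Phi T,\quad \Phi(0,\lm)=I,\qquad M(\lm)=\Phi(\ell,\lm),\qquad
\Delta=\tr M .
$$
If $M_0$ is the traceless part of $M$, then
$\langle M_0,M_0\rangle=4-\Delta^2$. For real $\lm$ the matrix $M$ is unitary.
Hence the zeros of $4-\Delta^2$ are symmetric with respect to $\R$, and the real
ones have even order. Since $\gamma$ is closed,
\begin{equation}\label{area}
M=I+\lm^2A+O(\lm^3),\qquad 4-\Delta^2=|A|^2\lm^4+O(\lm^5),\qquad
A=\frac12\oint\gamma\times d\gamma .
\end{equation}

\begin{defn}
A system of $n$ cuts ($n\geq1$) is a family of disjoint smooth arcs
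$C_1,\dots,C_n$ in $\C\smallsetminus\{0\}$. The arc $C_j$ goes from $\bar E_j$
to $E_j$, where $\im E_j>0$; it is invariant under conjugation and crosses $\R$
once, transversally.
\end{defn}
We denote by $\Omega$ the complement of the cuts in the Riemann sphere, and by
$f_+$, $f_-$ the boundary values of $f$ on the left and on the right of a cut.
We set
$$
y_j=\sqrt{(\lm-E_j)(\lm-\bar E_j)},\qquad y=y_1\cdots y_n ,
$$
where $y_j$ is holomorphic in $\C\smallsetminus C_j$ and $y_j\sim\lm$ at
infinity. When $E=(E_1,\dots,E_n)$ varies slightly, the cuts follow it inside
fixed disjoint neighbourhoods.

A function is called \emph{real} if $f(\bar\lm)=\overline{f(\lm)}$. The part of
$\Omega$ in the upper half plane is simply connected. By Schwarz reflection, a
holomorphic function without zeros in $\Omega\smallsetminus\{\infty\}$
therefore has a real square root if it is positive on $\R\cap\Omega$, and it is
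of the form $e^{id}$ with $d$ real if it has modulus $1$ on $\R\cap\Omega$.

Let $f$ be holomorphic in the part of $\Omega$ near $C_j$. We say that $f$ has
the \emph{mean value} $c\in\C$ on $C_j$ if it is bounded near $C_j$ and
$f_++f_-=2c$ there. Equivalently, $(f-c)/y_j$ extends holomorphically across
$C_j$.

\section{The frequencies of a system of cuts}\label{freq}

\begin{lemma}\label{scalar}
\emph{(i)} A holomorphic function on $\Omega$ which has a mean value on each
cut is constant.\\
\emph{(ii)} Let $g$ be H\"older continuous on the cuts. There are unique
constants $c_1,\dots,c_n$ and a unique bounded holomorphic function $r$ on
$\Omega$ such that $r(\infty)=0$ and $r_++r_-=2(c_j-g)$ on $C_j$. If $g$ is
real, so are $r$ and the $c_j$.
\end{lemma}
\pf (i) Let $r$ have the mean values $c_j$. On $C_j$ we have $dr_-=-dr_+$, and
$r=c_j$ at both ends. By Stokes' formula the Dirichlet integral of $r$ is a
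multiple of
$$
\sum_j\int_{C_j}(\bar r_+dr_+-\bar r_-dr_-)=\sum_j2\bar c_j\int_{C_j}dr_+=0 .
$$
(ii) For any constants $c_j$ the function
\begin{equation}\label{cauchy}
r(\lm)=\frac{y(\lm)}{\pi i}\sum_j\int_{C_j}
\frac{c_j-g(\mu)}{y_+(\mu)}\,\frac{d\mu}{\mu-\lm}
\end{equation}
is bounded near the cuts and has the required boundary values (see \cite{Mus}).
It vanishes at infinity if and only if
\begin{equation}\label{moments}
\sum_j\int_{C_j}\frac{c_j-g(\mu)}{y_+(\mu)}\,\mu^a\,d\mu=0,\qquad
a=0,\dots,n-1 .
\end{equation}
This is a square linear system for the $c_j$, and by (i) it has only the zero
solution when $g=0$. So it is invertible. Uniqueness follows from (i), and
reality from uniqueness.\fin

If $g$ is holomorphic near the cuts, the integrals in (\ref{cauchy}) and
(\ref{moments}) can be taken on fixed loops around the cuts. The solution then
depends real analytically on $E$.

Let $Q$ be a real polynomial with $Q(0)=0$; all the polynomials denoted by $Q$
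will be of this kind. We apply the lemma to $g=Q$ and we set
$p_Q=Q+r-r(0)$. This is the only function such that $p_Q-Q$ is holomorphic on
$\Omega$, $p_Q(0)=0$, and $p_Q$ has a mean value on each cut.

\begin{defn}
The frequencies $\om_j(Q)$ are the mean values of $p_Q$ on the cuts $C_j$, and
the drift is $v(Q)=p_Q'(0)$. We set
$$
\om(Q)=(\om_1(Q),\dots,\om_n(Q)),\qquad F(Q)=(\om(Q),v(Q))\in\R^{n+1}.
$$
\end{defn}
These quantities are linear in $Q$. We shall use in particular $Q_1=\lm$ and
$Q_2=\lm^2$, and we write $p=p_{Q_1}$, $q=p_{Q_2}$, $\om=\om(Q_1)$.

\begin{exam}\label{onecut} The case of one cut.\\
Let $0<x<1$, $\ep>0$, and let $C(x,\ep)$ be the segment with ends
$(x\pm i\sqrt{1-x^2})/\ep$. Let
$$
h(w)=\sqrt{1-2xw+w^2},\qquad h(0)=1,
$$
the branch being such that $h(\ep\lm)$ is holomorphic off $C(x,\ep)$. Then
$h(w)\sim-w$ at infinity, so that
$$
p=\frac{1-h(\ep\lm)}{\ep},\qquad \om=\frac1\ep,\qquad v(Q_1)=x .
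$$
\end{exam}

\begin{lemma}\label{flows}
$F$ maps the polynomials $Q$ of degree at most $n+1$ isomorphically onto
$\R^{n+1}$. In particular $F(Q)=0$ for some $Q$ of degree $n+2$.
\end{lemma}
\pf If $F(Q)=0$ then $p_Q/(\lm^2y)$ is entire. If $\deg Q\leq n+1$ it tends to
$0$ at infinity, so $Q=0$. The two spaces have the same dimension.\fin

We say that a system of cuts is \emph{regular} if, for each $j$, the function
$u_j=(p-\om_j)/y_j$ does not vanish at $E_j$. The next lemma is a form of the
argument behind the isoperiodic deformations of Grinevich and Schmidt
\cite{GS}.

\begin{lemma}\label{subm}
At a regular system of cuts, the map $E\mapsto F(Q_1)$ is a submersion.
\end{lemma}
\pf By lemma~\ref{flows} any vector of $\R^{n+1}$ can be written $F(Q)$. Let
$S$ be the polynomial part of $Qy/\lm^2$ at infinity, and set
$$
f=p_Q-\lm^2S/y .
$$
This function is real and holomorphic on $\Omega$, infinity included. We have
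$f(0)=0$ and $f'(0)=v(Q)$, and $y_j(f-\om_j(Q))$ is holomorphic across $C_j$.

Now consider a variation $\dot E$, and let $\dot p$ be the variation of $p$ at
fixed $\lm$. It is real, holomorphic on $\Omega$, and vanishes at $0$. By
differentiating $p=\om_j+y_ju_j$ we see that $y_j(\dot p-\dot\om_j)$ is
holomorphic across $C_j$, and that its value at $E_j$ is
$-\frac12u_j(E_j)(E_j-\bar E_j)\dot E_j$. We choose $\dot E_j$ so that this is
the value of $y_j(f-\om_j(Q))$ at $E_j$. By reality the values at $\bar E_j$
agree too. Thus $\dot p-f$ has the mean value $\dot\om_j-\om_j(Q)$ on $C_j$,
and it vanishes by lemma~\ref{scalar}. So the variation of $F(Q_1)$ is
$F(Q)$.\fin

\section{Loop group representation of filaments}\label{rep}

We describe finite gap solutions by a factorization problem with constant
jumps. For the nonlinear Schr\"odinger equation this is done in \cite{KS}, and
the proof of solvability below is the usual vanishing argument (see
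\cite{Zhou}).

Given a system of cuts, let
$$
N_j(\lm)=\exp\left(\frac i2\log\frac{\lm-E_j}{\lm-\bar E_j}\ e_1\right),
$$
where the logarithm is holomorphic off $C_j$ and vanishes at infinity. The
following properties are immediate.
\begin{itemize}
\item $N_j(\bar\lm)^*N_j(\lm)=I$, and $N_j^{\pm1}=O(|y_j|^{-1/2})$ near $C_j$.
\item $N_{j+}=WN_{j-}$ on $C_j$, where $W=\exp(\pm\pi e_1)$ satisfies
$WeW^{-1}=-e$.
\item $y_jN_j^{-1}eN_j$ is a polynomial in $\lm$.
\end{itemize}

\begin{thm}\label{birkhoff}
For each $\ph\in\T^n$ there is a unique holomorphic map
$\Psi(\ph,\cdot)\colon\Omega\to SL_2(\C)$ such that $\Psi(\ph,0)=I$ and
\begin{equation}\label{local}
N_j^{-1}\exp(\ph_je)\,\Psi\quad\text{extends holomorphically across }C_j,
\qquad j=1,\dots,n .
\end{equation}
It satisfies $\Psi(\ph,\bar\lm)^*\Psi(\ph,\lm)=I$, and it depends smoothly on
$\ph$ and $E$.
\end{thm}
\pf Adding $2\pi$ to $\ph_j$ only changes a sign in (\ref{local}). The column
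vectors which satisfy (\ref{local}) are the sections of a holomorphic bundle of
rank $2$ on the sphere, with trivial determinant. For two global sections
$\xi,\xi'$, the function $\xi(\bar\lm)^*\xi'(\lm)$ is holomorphic on the whole
sphere, hence constant. So a section which vanishes at $0$ vanishes on
$\R\cap\Omega$, and is zero. By the Birkhoff--Grothendieck theorem the bundle
is trivial. The columns of $\Psi$ are the two sections whose values at $0$ form
the canonical basis. The functions $\det\Psi$ and
$\Psi(\ph,\bar\lm)^*\Psi(\ph,\lm)$ are constant. Lastly, $\Psi$ is the solution
of a uniquely solvable factorization problem on fixed loops around the cuts,
so it depends smoothly on the data (see \cite{PS,Zhou}).\fin

We obtain two smooth maps from $\T^n$ to $\R^3$, the second one of unit length:
$$
Y(\ph)=\partial_\lm\Psi(\ph,0),\qquad
T(\ph)=\Psi(\ph,\infty)^{-1}\,e\,\Psi(\ph,\infty).
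$$

\begin{thm}\label{solution}
Let $\ph^0\in\T^n$ and $\ph=\ph^0+s\,\om(Q_1)+t\,\om(Q_2)$. Then
\begin{equation}\label{formula}
\gamma(s,t)=\bigl(s\,v(Q_1)+t\,v(Q_2)\bigr)e+Y(\ph)
\end{equation}
is a solution of (\ref{vfe}), and $\gamma_s=T(\ph)$.
\end{thm}
\pf We set
\begin{equation}\label{frame}
\Phi(s,t,\lm)=\Psi(\ph^0,\lm)^{-1}\exp\bigl((sp+tq)e\bigr)\Psi(\ph,\lm).
\end{equation}
Near $C_j$, up to holomorphic factors on both sides, this is
$$
\exp\Bigl(\bigl(s(p-\om_j(Q_1))+t(q-\om_j(Q_2))\bigr)N_j^{-1}eN_j\Bigr),
$$
which is holomorphic across $C_j$. So $\Phi$ is entire in $\lm$, and $\Phi=I$
at $\lm=0$. At infinity we have
$\Psi^{-1}e\Psi=T+\lm^{-1}V+O(\lm^{-2})$, and $\langle T,V\rangle=0$ because
the left hand side has constant determinant. Since $p=\lm+O(1)$ and
$q=\lm^2+O(1)$, Liouville's theorem gives
$$
\Phi^{-1}\Phi_s=\lm T,\qquad \Phi^{-1}\Phi_t=\lm^2T+\lm V .
$$
The coefficient of $\lm^2$ in the zero curvature equation is $-T_s=T\times V$,
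whence $V=T\times T_s$. Finally we use Sym's formula \cite{Sym}: we have
$\partial_\lm\Phi(s,t,0)=\gamma(s,t)-Y(\ph^0)$, so $\gamma_s=T$ and
$\gamma_t=V$.\fin

The filament (\ref{formula}) is closed, with period $\ell$ in $s$, as soon as
\begin{equation}\label{closed}
\ell\,\om\in2\pi\Z^n,\qquad v(Q_1)=0 .
\end{equation}

\begin{exam}\label{helix} The helix.\\
For the single cut $C(x,\ep)$, the map $\Psi$ depends only on $x$, $\ph$ and
$\ep\lm$. By uniqueness $\Psi(\ph,\lm)=\exp(-\ph e)\Psi(0,\lm)\exp(\ph e)$. So
$\langle Y,e\rangle$ is constant, and (\ref{formula}) is a helix with
$\langle T,e\rangle=v(Q_1)=x$.
\end{exam}

\section{Approximation of a closed curve}\label{app}

We need the following density theorem for finite gap curves (see \cite{KK},
and \cite{Gri} for the earlier version for smooth curves).

\begin{thm}[Grinevich; Klein and Kilian]\label{dense}
The closed finite gap curves are dense, for the $W^{2,2}$ topology, among the
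closed curves in $\R^3$. For such a curve $4-\Delta^2$ has only finitely many
zeros of odd order.
\end{thm}
By a homothety we may suppose that the approximating curves have the same
length as the given one. We now show that their spectrum may be taken simple.

\begin{lemma}\label{simple}
Any smooth closed curve $\Gamma$ of length $\ell$ is a $C^1$ limit of closed
curves of length $\ell$ with the following properties.\\
\emph{(i)} The function $4-\Delta^2$ has finitely many non-real zeros, and they
are simple.\\
\emph{(ii)} $|4-\Delta^2|\geq c\,e^{\ell|\im\lm|}$ on a sequence of concentric
circles whose radii tend to infinity, for some $c>0$.
\end{lemma}
\pf After a small perturbation, $\Gamma$ is not a (possibly multiply covered)
circle, and $A\neq0$ in (\ref{area}). These two conditions are open.

\emph{The large zeros.} Let $K(s)\in SU(2)$ be a parallel frame of a curve
$\gamma$. Thus $T=KeK^{-1}$, the vector $\kappa=K^{-1}K_s$ is orthogonal to
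$e$, and $K(\ell)=K(0)\exp(-\theta e)$. Near $\Gamma$, both $\kappa\in L^2$ and
$\theta$ can be chosen to depend continuously on $\gamma\in W^{2,2}$. We have
$\Delta=\tr(Z(\ell)\exp(\theta e))$, where
$$
Z_s=Z(\lm e+\kappa),\qquad Z(0)=I .
$$
The propagator of this equation over an interval of length $a$ has norm at most
$e^{a|\im\lm|/2}$. By Duhamel's formula, a change $\kappa'-\kappa$ of the
potential changes $Z(\ell)$ by at most
$\|\kappa'-\kappa\|_{L^1}e^{\ell|\im\lm|/2}$. For the smooth curve $\Gamma$, an
integration by parts gives
$Z(\ell)=\exp(\ell\lm e)+O(|\lm|^{-1}e^{\ell|\im\lm|/2})$. So for each $\eta>0$
there is a $W^{2,2}$ neighbourhood $\mathcal U$ of $\Gamma$ on which
$$
\Bigl|\Delta-2\cos\frac{\ell\lm+\theta_\Gamma}{2}\Bigr|
\leq\eta\,e^{\ell|\im\lm|/2}
$$
for all large $|\lm|$, uniformly.

Consider the discs of radius $1/\ell$ centred at the points of
$(2\pi\Z-\theta_\Gamma)/\ell$, and take $\eta$ small. For large $|\lm|$ the
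inequality in (ii) holds outside these discs, which proves (ii). By Rouch\'e's
theorem each distant disc contains exactly two zeros. If one of them is not
real, the other one is its conjugate. Hence there is $R$ such that, for all
curves of $\mathcal U$, the non-real zeros with $|\lm|\geq R$ are simple. We
enlarge $R$ and shrink $\mathcal U$ so that there is no zero on $|\lm|=R$.

\emph{The zeros in $|\lm|<R$.} Among the smooth curves of $\mathcal U$, choose
one for which the number of distinct zeros in this disc is maximal. For the
nearby smooth curves the multiplicities are then constant, and the zeros move
differentiably in smooth families. We claim that a zero $\lm_0\neq0$ is simple.

Suppose that it is not. Every smooth periodic field $\dot T\perp T$ with zero
integral is the variation of a family of closed curves, because
$T\mapsto\int T\,ds$ is a submersion at a closed curve. At the fixed point
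$\lm_0$ we have
$$
\dot M=\lm_0\Bigl(\int_0^\ell\Phi\dot T\Phi^{-1}ds\Bigr)M .
$$
Since $\Delta=\pm2$ and $\partial_\lm\Delta=0$ at the moving zero, we also have
$\tr\dot M=0$. If $M(\lm_0)\neq\pm I$ for one of the nearby curves, we work
with this curve and we take $X=M_0(\lm_0)$. Otherwise
$\dot M+\dot\lm_0\,\partial_\lm M=0$ for all variations, and we take a
traceless $X\neq0$ with $\tr(X\partial_\lm M)=0$. In both cases
$N=\Phi^{-1}X\Phi$ is not zero, and
$$
N_s=\lm_0\,N\times T,\qquad
\int_0^\ell\langle\dot T,N\rangle\,ds=0\quad\text{for all }\dot T .
$$
The second relation gives $N=c+fT$ with $c\in\C^3$ constant. The first one then
shows that $f$ is constant and that $fT_s=\lm_0\,c\times T$. If $f=0$ then $c$
is parallel to all the $T(s)$, so $N=0$, which is excluded. Thus
$T_s=\operatorname{Re}(\lm_0c/f)\times T$, and the curve is a closed helix,
that is, a circle. This contradiction proves the claim.

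\emph{Conclusion.} We approximate the chosen curve by theorem~\ref{dense}. By
(\ref{area}) the zero at $0$ keeps the order $4$, and by Hurwitz's theorem the
other zeros in $|\lm|<R$ remain simple. So all the non-real zeros are simple,
and there are finitely many of them.\fin

\begin{thm}\label{start}
Let $\gamma$ be a closed curve of length $\ell$ with the properties (i) and
(ii) of lemma~\ref{simple}. There are a regular system of cuts which satisfies
(\ref{closed}), and a point $\ph^0\in\T^n$, such that
$\gamma(s)=Y(\ph^0+s\om)$ after a rigid motion.
\end{thm}
\pf \emph{The polynomial Killing field.} Let $E_1,\dots,E_n$ be the zeros of
$4-\Delta^2$ in the upper half plane, and choose cuts with these ends. Then
$4-\Delta^2=f^2y^2$, where $f$ is real, entire, and has only real zeros. We set
$$
L(s,\lm)=f^{-1}\,\Phi^{-1}M_0\Phi,\qquad\text{so that}\quad
\langle L,L\rangle=y^2,\quad L_s=[L,\lm T].
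$$
For real $\lm$ the vector $L$ is real, of length $|y|$. So it has no poles. The
matrix $\Phi^{-1}M\Phi$ is the monodromy based at $s$, and its norm is at most
$e^{\ell|\im\lm|/2}$. By (ii), $L$ is therefore a polynomial of degree $n$ in
$\lm$. Its leading coefficient $L_n$ is a unit vector which commutes with $T$,
and we choose the sign of $f$ so that $L_n=T$. Thus $L$ is a solution of the
autonomous equation
\begin{equation}\label{lax}
L_s=[L,\lm L_n].
\end{equation}
We have $n\geq1$, since otherwise $T$ would be constant.

\emph{The phases.} We now diagonalize $L=L(0,\cdot)$. The lines of row vectors
$\xi$ such that $\xi L=-\frac i2y\,\xi$ form a holomorphic line bundle on the
compact Riemann surface of $y$. The domain $\Omega$ is one half of this
surface. On a non-compact neighbourhood of its closure the bundle is trivial,
and we choose a section $\xi=(\xi_1,\xi_2)$ without zeros there. Let $B$ be the
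matrix whose rows are $\xi$ and
$\hat\xi(\lm)=(-\overline{\xi_2(\bar\lm)},\overline{\xi_1(\bar\lm)})$. On the
real axis $B$ is a positive multiple of a matrix of $SU(2)$, so $BL=y\,eB$
there, and hence everywhere.

It follows that $\det B$ vanishes only at the branch points. There it vanishes
to the same order as $y$. Indeed $(\det B)L=y\operatorname{adj}(B)\,eB$; at a
branch point $L\neq0$ because the zeros of $y^2$ are simple, and
$\operatorname{adj}(B)\,eB\neq0$ because the two rows of $B$ are proportional
and not zero.

Let $\Psi_1=B/\sqrt{\det B}$, with a real square root. This map is holomorphic
on $\Omega$, takes its values in $SU(2)$ on the real axis, and is
$O(|y|^{-1/2})$ near the cuts. Its jump $\Psi_{1+}\Psi_{1-}^{-1}$ is
antidiagonal, since $y_+=-y_-$. The upper right entry of the jump is the product
of the ratio of the proportional vectors $\xi_+$, $\hat\xi_-$ and of a square
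root of $\det B_-/\det B_+$. So it is H\"older continuous and without zeros on
the closed cuts. We can thus write
$$
\Psi_{1+}=\exp(2ge)\,W\,\Psi_{1-}
$$
with $g$ H\"older continuous, and $g$ is real because
$\Psi_1(\bar\lm)^*\Psi_1(\lm)=I$.

Lemma~\ref{scalar} provides a real bounded $r$ and real constants $\ph^0_j$
with $r_++r_-=2(\ph^0_j+g)$ on $C_j$. Then $\Psi_2=\exp(-re)\Psi_1$ has the
jump $\exp(-2\ph^0_je)W$. Hence $N_j^{-1}\exp(\ph^0_je)\Psi_2$ has no jump. It
is $O(|y_j|^{-1})$, so its singularities are removable. This shows that
$\Psi_2=\Psi(\ph^0,\cdot)\Psi_2(0)$. After a rotation of $\gamma$ we have
$$
L(0,\cdot)=y\,\Psi(\ph^0,\cdot)^{-1}e\,\Psi(\ph^0,\cdot).
$$
By (\ref{frame}), the map $y\,\Psi^{-1}e\Psi$ taken at $\ph=\ph^0+s\om$ is also
a polynomial of degree $n$ which solves (\ref{lax}), and its leading
coefficient is $T(\ph)$. The two solutions of (\ref{lax}) coincide. So, up to a
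translation, $\gamma$ is the curve (\ref{formula}) at $t=0$, and its extended
frame is (\ref{frame}).

\emph{The closing conditions.} On $\Omega\smallsetminus\{\infty\}$ we have
$$
\Psi(\ph^0,\cdot)\,M\,\Psi(\ph^0,\cdot)^{-1}=\tfrac12\Delta\,I+fy\,e
=\exp(\ell\tilde p\,e)
$$
for a real holomorphic function $\tilde p$ with $\tilde p(0)=0$. The two
boundary values of this diagonal matrix on a cut are inverse to each other. So
$\tilde p$ has on each cut a mean value which belongs to $(2\pi/\ell)\Z$. By
(\ref{frame}),
$$
\exp(\ell(\tilde p-p)e)=\Psi(\ph^0+\ell\om,\cdot)\,\Psi(\ph^0,\cdot)^{-1},
$$
so $\tilde p-p$ is holomorphic at infinity. Lemma~\ref{scalar} gives
$\tilde p=p$. Thus $\ell\om\in2\pi\Z^n$, and $p'(0)=0$ by (\ref{area}). Lastly
$4-\Delta^2=4\sin^2(\ell y_ju_j/2)$ near $C_j$. The zero $E_j$ is simple, so
$u_j(E_j)\neq0$.\fin

\section{Coiling a filament}\label{coil}

In this section an integer $n_0\geq1$ and a point $\ph^0\in\T^{n_0}$ are fixed.
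For a system of $n\geq n_0$ cuts we set
$$
F_0(Q)=(\om_1(Q),\dots,\om_{n_0}(Q),v(Q))\in\R^{n_0+1}.
$$

\begin{defn}\label{frozen}
A frozen system of degree $k$ and length $\ell$ consists of a system of
$n\geq n_0$ cuts and a polynomial $Q$ of degree $k$ such that:
\begin{itemize}
\item[(a)] the closing conditions (\ref{closed}) hold;
\item[(b)] $F_0(Q)=0$;
\item[(c)] the map $(E,Q)\mapsto(F(Q_1),F_0(Q))$ is a submersion at this point,
when $Q$ varies among the polynomials of degree $k$.
\end{itemize}
Its curves are the closed curves of length $\ell$
$$
\gamma_\psi(s)=Y\bigl((\ph^0,\psi)+s\om\bigr),\qquad\psi\in\T^{n-n_0}.
$$
\end{defn}
By (b) and the linearity of $F_0$, the direction of $Q$ lies in the kernel of
the differential in (c). So we may suppose that $Q$ is monic, and let it vary
only among monic polynomials.

\subsection{The case of one cut}

The Legendre polynomials $P_i$ are defined by $1/h(w)=\sum_{i\geq0}P_i(x)w^i$,
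with $h$ as in example~\ref{onecut}. Their zeros are simple, and two
consecutive ones have no common zero. Let $k\geq3$, and let $x_0\in(0,1)$ be
the largest zero of $P_{k-1}$. For $b\in\R^{k-1}$ we write
$$
Q^b=\lm^k+b_{k-1}\lm^{k-1}+\dots+b_1\lm .
$$
We first show that on a thin helix a flow of degree $k-1$ can imitate, for
bounded $\lm$, any monic flow of degree $k$.

\begin{lemma}\label{legendre}
There are a number $x=x(b,\ep)$ and a real function $f(\lm)=f(\lm;b,\ep)$,
analytic in all their arguments for bounded $b,\lm$ and small $|\ep|$, with the
following properties.\\
\emph{(i)} For $\ep=0$ we have $x=x_0$ and $f=Q^b$.\\
\emph{(ii)} For $\ep>0$, $f$ is the function $p_{\tilde Q}$ of the single cut
$C(x,\ep)$, for a polynomial $\tilde Q$ of degree $k-1$ which depends smoothly
on $(b,\ep)$.
\end{lemma}
\pf For small $\tau\in\R^{k-1}$, the implicit function theorem defines
$x(\tau)$ near $x_0$ by
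$$
P_{k-1}(x)+\sum_{i=1}^{k-1}\tau_iP_{k-1-i}(x)=0 .
$$
This says that the coefficient of $w^{k-1}$ in $(1+\sum\tau_iw^i)/h(w)$
vanishes. If $S(w)$ is the Taylor polynomial of degree $k-2$ of this quotient,
we thus have
$$
S(w)h(w)-1=\sum_{i=1}^{k-1}\tau_iw^i+w^k\rho(w,\tau),
$$
where $\rho$ is analytic and $\rho_0=\rho(0,0)=-P_k(x_0)\neq0$. We take
$\tau_i=\rho_0b_i\ep^{k-i}$ and
$$
f(\lm)=\frac{S(\ep\lm)h(\ep\lm)-1}{\rho_0\,\ep^k}
=\sum_{i=1}^{k-1}b_i\lm^i+\lm^k\,\frac{\rho(\ep\lm,\tau)}{\rho_0}.
$$
The second expression gives the analyticity and (i). By the first one, $f$ is
holomorphic off $C(x,\ep)$, has a mean value on this cut, and vanishes at $0$.
The leading coefficient of $S$ is close to $P_{k-2}(x_0)\neq0$, so $f$ has a
pole of order exactly $k-1$ at infinity. We take for $\tilde Q$ its principal
part there.\fin

\subsection{The general case}

\begin{thm}\label{lower}
Consider a frozen system of degree $k\geq3$ and length $\ell$, with $n$ cuts,
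ends $E^*$ and frequencies $\om^*=\om(Q_1)$. For a sequence of values
$\ep\to0^+$ there are frozen systems of degree $k-1$ and length $\ell/x_0$,
with $n+1$ cuts, such that:
\begin{itemize}
\item the ends of the first $n$ cuts tend to $E^*$, and
$\om_j(Q_1)=x_0\,\om^*_j$ for $j\leq n$;
\item the last cut is $C(x,\ep)$, and $x\to x_0$.
\end{itemize}
\end{thm}
\pf Let $Q^{b^*}$ be the given polynomial. We take $(E,b,\ep)$ near
$(E^*,b^*,0)$, and $x=x(b,\ep)$. We set $h_\ep(\lm)=h(\ep\lm)$ and
$$
f_1=\frac{1-h_\ep}{\ep},\qquad f_2=f(\,\cdot\,;b,\ep).
$$
On a fixed disc which contains $0$ and the $n$ old cuts, these three functions
are analytic in $(b,\ep)$. For $\ep=0$ they are equal to $1$, $x_0\lm$ and
$Q^b$.

For $f=f_1$ or $f_2$, we look for real constants $c_1,\dots,c_n$ and a bounded
function $r$, holomorphic off the old cuts, such that
$$
r(\infty)=0,\qquad r_++r_-=2\,\frac{c_j-f}{h_\ep}\quad\text{on }C_j,\ j\leq n .
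$$
This is the problem (\ref{cauchy})--(\ref{moments}) with $c_j-g$ replaced by
$(c_j-f)/h_\ep$. The linear system is invertible for $\ep=0$. So the solution
exists, and it is analytic in $(E,b,\ep)$ near $(E^*,b^*,0)$.

For $\ep>0$ we adjoin the cut $C_{n+1}=C(x,\ep)$, and we consider
\begin{equation}\label{newp}
f+h_\ep\,r-r(0).
\end{equation}
This function vanishes at $0$, and differs from $f$ by a function which is
bounded at infinity. It has the mean value $c_j-r(0)$ on $C_j$ for $j\leq n$.
It also has a mean value on $C_{n+1}$, because $h_\ep$ changes sign there.
Therefore (\ref{newp}) is the function $p_{Q_1}$ of the $n+1$ cuts if $f=f_1$,
and their function $p_{\tilde Q}$ if $f=f_2$.

Let $H(E,b,\ep)\in\R^{n+1}\times\R^{n_0+1}$ consist of the numbers
$\om_1(Q_1),\dots,\om_n(Q_1)$, $v(Q_1)$ and $F_0(\tilde Q)$, computed for the
$n+1$ cuts. By (\ref{newp}), $H$ extends analytically through $\ep=0$, and
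$$
H(E,b,0)=\bigl(x_0F(Q_1),\,F_0(Q^b)\bigr),
$$
where the right hand side is computed for the $n$ old cuts. The remaining
frequency is
\begin{equation}\label{lastfreq}
\om_{n+1}(Q_1)=\frac1\ep-r(0),
\end{equation}
where $r$ is the function attached to $f_1$.

By (c), $H$ is a submersion with respect to $(E,b)$ at $(E^*,b^*,0)$. So there
is a continuous path $(E(\ep),b(\ep))$ issued from $(E^*,b^*)$ on which
$$
H(E(\ep),b(\ep),\ep)=\bigl((x_0\om^*,0),\,0\bigr).
$$
Along this path (\ref{lastfreq}) is continuous and tends to infinity as
$\ep\to0^+$. Hence it belongs to $(2\pi x_0/\ell)\Z$ for a sequence of values
$\ep\to0^+$. For these values, (a) and (b) hold with the length $\ell/x_0$ and
the polynomial $\tilde Q$.

It remains to check (c). The derivative of (\ref{lastfreq}) with respect to
$\ep$ is $-\ep^{-2}+O(1)$. Its other first derivatives, and those of $H$, are
bounded, and a maximal minor of $\partial H/\partial(E,b)$ stays away from $0$.
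So $(E,b,\ep)\mapsto(H,\om_{n+1}(Q_1))$ is a submersion for small $\ep>0$. This
map factors through the map of condition (c) for the new system, which is
therefore a submersion too.\fin

\subsection{The shape of the coiled curves}

Let us call two smooth embeddings $\alpha,\beta\colon\R/\ell\Z\to\R^3$
\emph{$\delta$-isotopic} if $|\alpha-\beta|<\delta$ and if
$(1-u)\alpha+u\beta$ is an embedding for all $u\in[0,1]$.

\begin{thm}\label{shape}
In theorem~\ref{lower}, suppose that all the curves $\gamma_\psi$ of the given
system are embedded, and let $\delta>0$. Denote by
$\tilde\gamma_{\psi,\chi}$, where $\chi\in\T$, the curves of the new system.
If $\ep$ is small enough, then for all $\psi$ and $\chi$ the curve
$s\mapsto\tilde\gamma_{\psi,\chi}(s/x_0)$ is embedded and $\delta$-isotopic to
$\gamma_\psi$.
\end{thm}
\pf Let $(\ph,\ph')\in\T^n\times\T$. We consider three maps given by
theorem~\ref{birkhoff}: the map $\Psi$ of the first $n$ cuts of the new system,
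with phases $\ph$; the map $\Psi^{\rm h}$ of the cut $C(x,\ep)$ alone, with
phase $\ph'$; and the map $\tilde\Psi$ of all the $n+1$ cuts. All the following
estimates are uniform in the phases. By (\ref{local}),
$$
R_{\rm in}=\Psi^{-1}\tilde\Psi\qquad\text{and}\qquad
R_{\rm out}=\bigl(\Psi^{\rm h}\,\Psi(\infty)\bigr)^{-1}\tilde\Psi
$$
are holomorphic respectively inside and outside the circle
$|\lm|=\ep^{-1/2}$, infinity included. On this circle
$\Psi=\Psi(\infty)+O(\sqrt\ep)$, and $\Psi^{\rm h}=I+O(\sqrt\ep)$ by
example~\ref{helix}. Hence $R_{\rm in}=(I+O(\sqrt\ep))R_{\rm out}$ there.

Since $R_{\rm in}(0)=I$, the Fourier series of $R_{\rm in}-I$ on the circle has
only positive modes, whereas that of $R_{\rm out}-I$ has none. For the
normalized $L^2$ norm we get
$$
\|R_{\rm in}-I\|^2+\|R_{\rm out}-I\|^2=\|R_{\rm in}-R_{\rm out}\|^2
\leq C\ep\,\|R_{\rm out}\|^2 .
$$
So both norms on the left are $O(\sqrt\ep)$. By Cauchy's formula,
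$R_{\rm in}'(0)=O(\ep)$ and $R_{\rm out}(\infty)=I+O(\sqrt\ep)$. With obvious
notations, this means that
$$
\tilde Y=Y+O(\ep),\qquad
\tilde T=\Psi(\infty)^{-1}T^{\rm h}\,\Psi(\infty)+O(\sqrt\ep).
$$
In particular $\langle\tilde T,T\rangle=\langle T^{\rm h},e\rangle+O(\sqrt\ep)
=x+O(\sqrt\ep)$.

Now let $\alpha=\gamma_\psi$ and $\beta(s)=\tilde\gamma_{\psi,\chi}(s/x_0)$.
The first $n$ phases of $\beta(s)$ are exactly those of $\alpha(s)$, and the
first $n$ cuts tend to the given ones. So as $\ep\to0$ we have, uniformly in
$s$, $\psi$ and $\chi$,
$$
|\beta-\alpha|\to0,\qquad\langle\beta',\alpha'\rangle\to1,\qquad
|\beta'|=1/x_0 .
$$
The curves $\alpha$ form a compact family of embeddings. So there are
$a,d>0$, independent of $\psi$, such that $|\alpha'(s)-\alpha'(s_1)|<x_0/2$
when $s,s_1$ are at distance at most $a$ in $\R/\ell\Z$, and
$|\alpha(s)-\alpha(s_1)|\geq d$ otherwise. Let $\ep$ be so small that
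$\langle\beta',\alpha'\rangle>1/2$ and $|\beta-\alpha|<\min(\delta,d/2)$.

For $|s-s_1|\leq a$, both $\alpha'(s)$ and $\beta'(s)$ then have a positive
component along $\alpha'(s_1)$. Hence $(1-u)\alpha+u\beta$ is an immersion, and
it separates the points at distance at most $a$. It separates the other points
because $|\beta-\alpha|<d/2$.\fin

\section{Filaments which keep a prescribed shape}\label{last}

\begin{thm}\label{main}
Let $\Gamma\colon\R/\ell\Z\to\R^3$ be a smooth embedded closed curve,
parametrized by arc length, and let $\delta>0$. There exist numbers
$\tilde\ell<9\ell$ and $b$, and a smooth solution
$\gamma\colon(\R/\tilde\ell\Z)\times\R\to\R^3$ of the vortex filament equation,
quasi-periodic in time, such that for all $t\in\R$:
\begin{itemize}
\item[(i)] $|\gamma(s+bt,t)-\Gamma(s\ell/\tilde\ell)|<\delta$ for all $s$;
\item[(ii)] $\gamma(\cdot,t)$ is embedded, and is isotopic to $\Gamma$ inside
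the $\delta$-neighbourhood of $\Gamma$.
\end{itemize}
\end{thm}
\pf By lemma~\ref{simple} and theorem~\ref{start}, after a rigid motion,
$\Gamma$ is $\delta/2$-isotopic to a curve $Y(\ph^0+s\om)$. This curve is given
by a regular system of $n_0$ cuts which satisfies (\ref{closed}). By
lemma~\ref{flows} there is a polynomial $Q$ of degree $n_0+2$ with $F(Q)=0$.

The map $F(Q_1)$ does not depend on $Q$, and it is a submersion with respect to
$E$ by lemma~\ref{subm}. The map $F_0(Q)=F(Q)$ is a submersion with respect to
$Q$ by lemma~\ref{flows}. So we have a frozen system of degree $n_0+2$, and its
only curve is embedded.

We apply theorems~\ref{lower} and~\ref{shape} successively for
$k=n_0+2,\dots,3$, each time with the tolerance $\delta/(2n_0)$. We arrive at a
frozen system of degree $2$, with $2n_0$ cuts, a polynomial $Q=\lm^2+b\lm$ and
a length $\tilde\ell$. All its curves $\gamma_\psi$ are embedded. They satisfy
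$|\gamma_\psi(s)-\Gamma(s\ell/\tilde\ell)|<\delta$, and they are isotopic to
$\Gamma$ inside its $\delta$-neighbourhood.

Let $\gamma$ be the solution (\ref{formula}) of this system with initial phases
$(\ph^0,0)$. We have $Q=Q_2+bQ_1$, $v(Q_1)=0$ and $F_0(Q)=0$. Therefore
$$
\gamma(s+bt,t)=Y\bigl((\ph^0,0)+s\om+t\,\om(Q)\bigr)=\gamma_{\psi(t)}(s),
$$
where $\psi(t)=t\,(\om_{n_0+1}(Q),\dots,\om_{2n_0}(Q))$. This proves (i), (ii)
and the quasi-periodicity.

Lastly, the largest zero of $P_{k-1}$ is greater than $\cos(\pi/k)$, by the
inequality of Markov and Stieltjes (see \cite[\S6.21]{Sze}). Hence
$$
\frac{\ell}{\tilde\ell}>\prod_{k\geq3}\cos\frac\pi k=0.1149\ldots>\frac19 ,
$$
and the theorem is proved.\fin

\begin{cory}
Every tame knot type is carried by a smooth closed solution of (\ref{vfe})
which is embedded for all $t\in\R$. The same holds for every tame link type,
each component moving by (\ref{vfe}).
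\end{cory}
\pf We apply the theorem to each component of a smooth representative, with
$\delta$ so small that the $\delta$-neighbourhoods of the components are
disjoint.\fin

\begin{rmk}\emph{
The last and thinnest coil corresponds to $P_2(x_0)=0$, that is
$x_0=1/\sqrt3$. This is the angle for which the average of $T\otimes T$ over
one turn is a multiple of the identity. In the weak formulation of (\ref{vfe})
used in \cite{JS}, such an average exerts no force on the underlying curve. The
other coils make this cancellation exact.}
\end{rmk}

\begin{rmk}\emph{
Our solutions are exactly resonant, and we make no claim about their stability.
They are also tightly coiled, so theorem~\ref{main} is a statement about the
equation (\ref{vfe}) and not about the Euler equations.}
\end{rmk}

\end{document}
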